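\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\vol}{vol}
\newcommand{\T}{\mathcal T}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Lo}{\mathcal L}

\begin{document}

\title{Accidental parabolics in high dimensional families of Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monodromy group of a complete family of genus $g$ Riemann surfaces with more than $C\log g$ moduli contains a nonabelian free group fixing a simple closed curve, where $C$ is a universal constant. In particular, a cocompact lattice in $\PU(n,1)$ can be a purely pseudo-Anosov subgroup of the genus $g$ mapping class group only if $g$ is exponentially large in $n$.
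\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod(S)$ and Teichm\"uller space $\T$. When the fundamental group of a closed negatively curved manifold is embedded in $\Mod(S)$, its nontrivial reducible elements play the part of the accidental parabolics of a Kleinian group. The surface groups of Leininger and Reid \cite{LR} have only one such element, up to powers and conjugacy, and Leininger showed that this is enough to obstruct a Cannon--Thurston map \cite{L}. Kent and Leininger have since found surface groups with none, and they ask which hyperbolic manifold groups have type preserving representations into mapping class groups \cite[Question 4]{KL}. The question is central to the search for hyperbolic surface group extensions \cite{FMo}.

Here we study when accidental parabolics are unavoidable. Superrigidity \cite{FMa,Y} leaves real and complex hyperbolic lattices as the cases of interest among lattices in simple Lie groups. The general restrictions on these that we know of in the literature are linear in $g$. The virtual cohomological dimension of $\Mod(S)$ is $4g-5$ \cite{H}, and in the complex setting there is the following.

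\begin{theorem}[{\bf Diaz} \cite{D}] \label{diaz}
A complete subvariety of the moduli space $\T/\Mod(S)$ has dimension at most $g-2$.
\end{theorem}

We show that without accidental parabolics this bound drops to a logarithm. A \textbf{complete family} consists of a closed connected K\"ahler manifold $M$, a homomorphism $\rho:\pi_1(M)\to\Mod(S)$, and a $\rho$--equivariant holomorphic map $u:\widetilde M\to\T$. Its \textbf{monodromy group} is the image of $\rho$, and its \textbf{number of moduli} is the largest complex rank of $du$. A complete $n$--dimensional subvariety of moduli space gives a complete family with $n$ moduli, after passing to a level cover and resolving singularities.

A subgroup $G<\Mod(S)$ has \textbf{small curve stabilizers} if no nonabelian free subgroup of $G$ fixes the isotopy class of an essential simple closed curve. Purely pseudo-Anosov groups, convex cocompact groups, Veech groups and the groups of \cite{LR} all have this property. In the statements below, $C$ is a constant which depends on nothing, and in particular not on $g$.

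\begin{theorem} \label{main}
A complete family whose monodromy group has small curve stabilizers has at most $C\log g$ moduli.
\end{theorem}

\begin{remark}
Iterating Kodaira's construction gives complete subvarieties whose dimension is of the order of $\log g$ \cite[Chapter 2]{HM}, and the gap between these and Theorem \ref{diaz} is a long-standing problem. By Theorem \ref{main}, a construction of any larger order of magnitude must have free groups of reducible elements in its monodromy.
\end{remark}

With the work of Daskalopoulos and Mese on harmonic maps \cite{DM}, we obtain consequences in which no holomorphic map is assumed.

\begin{corollary} \label{groups}
Suppose $n>C\log g$.
\begin{enumerate}
\item Let $\Gamma$ be a cocompact lattice in $\PU(n,1)$, or the fundamental group of any closed aspherical K\"ahler manifold of complex dimension $n$, and assume $\Gamma$ is not virtually abelian. For every embedding $\Gamma\to\Mod(S)$, some nonabelian free subgroup of $\Gamma$ fixes a simple closed curve.
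\item If the fundamental group of a closed aspherical K\"ahler manifold of complex dimension $n+1$ has a normal subgroup isomorphic to $\pi_1(S)$, then it contains $\mathbb Z^2$. In particular it is not Gromov hyperbolic.
\end{enumerate}
\end{corollary}

The obstruction lies in the Weil--Petersson class, and is present for every group with small curve stabilizers. Divide the Weil--Petersson metric by the hyperbolic area of $S$, and let $\omega$ be the resulting K\"ahler form. For a $2$--form $\beta$ write $|\beta|^2=\sum_{i<j}\beta(e_i,e_j)^2$, where $(e_i)$ is an orthonormal basis. Thus $|\omega|^2=3g-3$.

\begin{theorem} \label{form}
If $G<\Mod(S)$ has small curve stabilizers, then there is a smooth $G$--invariant real $1$--form $\theta$ on $\T$ such that
$$|\omega-d\theta|^2\leq C\log g$$
at every point of $\T$.
\end{theorem}

We build $\theta$ by patching together bounded primitives of $\omega$, one for each closed curve on $S$. The primitives come from McMullen's proof \cite{McM} that moduli space is K\"ahler hyperbolic in the sense of Gromov \cite{G}. The main step is the construction of the partition of unity. Its value at $X\in\T$ is the law of the homotopy class of a random loop on $X$ of length about $\log g$, and we prove that this law varies slowly with $X$, uniformly over all of $\T$. Two earlier ideas lie behind the estimate: Thurston's description of the Weil--Petersson metric by random geodesics \cite{W2}, and the use of square roots of probability densities by Besson, Courtois and Gallot \cite{BCG}.

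The same partition of unity gives an inequality which needs no complex structure. Write $\lambda_0(\widetilde M)$ for the bottom of the spectrum of the Laplacian.

\begin{theorem} \label{energy}
Let $M$ be a closed connected Riemannian manifold, and suppose $\rho:\pi_1(M)\to\Mod(S)$ sends every nontrivial element to a pseudo-Anosov mapping class. Then every smooth $\rho$--equivariant map $u:\widetilde M\to\T$ satisfies
$$\lambda_0(\widetilde M)\vol(M)\leq C\log g\int_M|du|^2.$$
\end{theorem}

\begin{corollary} \label{signature}
Let $E$ be a Kodaira fibration with fiber genus $g$. If $\pi_1(E)$ contains no $\mathbb Z^2$, then the signature and Euler characteristic of $E$ satisfy
$$\sigma(E)\geq\frac{\chi(E)}{C\log g}.$$
\end{corollary}

For comparison, Atiyah's double covers \cite{At} have $\sigma=\chi/(2g-2)$.

These results fall short of a logarithmic bound for real hyperbolic lattices. For a closed hyperbolic $n$--manifold, Theorem \ref{energy} says that the mean of $|du|^2$ is at least $(n-1)^2/(4C\log g)$, but we have no upper bound to set against it. We also do not know whether the logarithm in Theorem \ref{main} is sharp.

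\section{The Weil--Petersson form revisited} \label{wpsection}

We regard a point $X\in\T$ as a hyperbolic metric $h$ on $S$ up to isotopy. Its area is $A=4\pi(g-1)$. A tangent vector $v$ at $X$ is represented by a unique harmonic Beltrami differential $\mu$, and we set
\begin{equation} \label{norm}
|v|^2=\frac1A\int_X|\mu|^2.
\end{equation}
All norms on $\T$ refer to this K\"ahler metric, for which $\Mod(S)$ acts by holomorphic isometries.

Locally on $\T$ the metric $h$ can be chosen to depend smoothly on $X$. Moreover, $v$ is tangent to a smooth path of hyperbolic metrics $h_t$ with $h_0=h$, whose derivative $\dot h$ at $t=0$ is trace free and satisfies $|\dot h(w,w)|\leq 2|\mu|\,h(w,w)$; see \cite{Ah,Tr}. Consequently the area form of $h_t$ has derivative zero at $t=0$. By the first variation formula, the distance between distinct points $x,y$ of the universal cover satisfies
\begin{equation} \label{variation}
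|\dot d(x,y)|\leq\int_{[x,y]}|\mu|\,ds.
\end{equation}

\begin{theorem}[{\bf McMullen} \cite{McM}] \label{mcmullen}
There is a universal constant $K$ and a smooth $(1,0)$--form $\theta_0$ on $\T$ with $d\theta_0=\omega$ and $|\theta_0|\leq K$.
\end{theorem}

The independence of $K$ from $g$ is essential for us, so we explain it. By \cite[Theorem 1.5]{McM}, a primitive of the unnormalized Weil--Petersson form is given at $X$, up to a universal factor, by the holomorphic quadratic differential $\phi$ which is the difference between the Fuchsian projective structure on $X$ and the quasi-Fuchsian one in a fixed Bers slice. By Nehari's inequality the pointwise hyperbolic norm of $\phi$ is at most $3/2$. Hence its pairing with $\mu$ is at most $\frac32\int_X|\mu|\leq\frac32A|v|$. Dividing by $A$ gives $\theta_0$.

Let $\Cl$ be the set of nontrivial conjugacy classes in $\pi_1(S)$, that is, of free homotopy classes of essential oriented closed curves. These need not be simple or primitive. We use the following standard facts.
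\begin{enumerate}
\item[(a)] A pseudo-Anosov mapping class fixes no element of $\Cl$ \cite{FLP}.
\item[(b)] An infinite subgroup of $\Mod(S)$ either preserves a multicurve or contains a pseudo-Anosov element. In the second case it is virtually cyclic or contains two independent pseudo-Anosov elements \cite{I}.
\item[(c)] A subgroup of $\Mod(S)$ is virtually abelian or contains a nonabelian free group \cite{I,McC}.
\end{enumerate}

\begin{lemma} \label{primitives}
Suppose $G<\Mod(S)$ has small curve stabilizers. Then there are smooth real $1$--forms $\theta_\alpha$ on $\T$, for $\alpha\in\Cl$, with
$$d\theta_\alpha=\omega,\qquad|\theta_\alpha|\leq K,\qquad f^*\theta_{f\alpha}=\theta_\alpha\quad\mbox{for all }f\in G.$$
\end{lemma}

\begin{proof}
By (a) and (b), the stabilizer $G_\alpha$ of $\alpha$ is finite or preserves a multicurve. In the second case a finite index subgroup fixes a simple closed curve. So by (c) and the hypothesis, $G_\alpha$ is virtually abelian.

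Let $\mathcal K$ be the set of smooth $(1,0)$--forms $\xi$ on $\T$ with $d\xi=\omega$ and $|\xi|\leq K$. It is convex, $\Mod(S)$--invariant, and contains $\theta_0$. For $\xi\in\mathcal K$ the difference $\xi-\theta_0$ is a closed $(1,0)$--form, hence holomorphic, and has norm at most $2K$. By Montel's Theorem, $\mathcal K$ is compact in the $C^\infty$ topology. The Markov--Kakutani Theorem gives a point of $\mathcal K$ fixed by a finite index abelian subgroup of $G_\alpha$, and the average of its finite $G_\alpha$--orbit is fixed by $G_\alpha$. For one $\alpha$ in each $G$--orbit, let $\theta_\alpha$ be the real part of this form. The remaining forms are then determined by equivariance.
\end{proof}

\section{Random loops and a partition of unity} \label{loopsection}

This section is devoted to the following statement, which involves no subgroup.

\begin{proposition} \label{partition}
There is a smooth, locally finite partition of unity $(\varphi_\alpha)_{\alpha\in\Cl}$ on $\T$ such that $\varphi_{f\alpha}\circ f=\varphi_\alpha$ for all $f\in\Mod(S)$, and such that for every tangent vector $v$
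\begin{equation} \label{fisher}
\sum_{\alpha\in\Cl}\frac{d\varphi_\alpha(v)^2}{\varphi_\alpha}\leq L|v|^2,
\end{equation}
where $L$ is at most a universal constant times $\log g$.
\end{proposition}

A smooth nonnegative function has zero derivative wherever it vanishes, and we omit the corresponding terms from sums such as (\ref{fisher}).

Fix, independently of $g$, a smooth function $\psi:[0,\infty)\to[0,\infty)$ which is constant near $0$, vanishes on $[1,\infty)$, and satisfies
\begin{equation} \label{mass}
\int_{\mathbb H^2}\psi(d(x,y))^2\,dy=1.
\end{equation}
Then $p_1(x,y)=\psi(d(x,y))^2$ is the transition density of a symmetric random walk on $\mathbb H^2$. Let $p_N$ be its density after $N$ steps.

In the upper half-plane, invariance under the maps $z\mapsto az+b$ shows that
$$\int p_1(z,w)\sqrt{\operatorname{Im}w}\,dw=\tau\sqrt{\operatorname{Im}z}$$
for some constant $\tau$. As $\operatorname{Im}w$ is harmonic, $\int p_1(i,w)\operatorname{Im}w\,dw=1$, and so $\tau<1$ by the Cauchy--Schwarz inequality. By Schur's test, the operator on $L^2(\mathbb H^2)$ with kernel $p_1$ has norm at most $\tau$. Thus $\int p_N(x,y)^2\,dy\leq\tau^{2N-2}\int p_1(x,y)^2\,dy$, and we may fix an integer $N\geq 2$, at most a universal constant times $\log g$, with
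\begin{equation} \label{choiceN}
A\int_{\mathbb H^2}p_N(x,y)^2\,dy\leq\frac14.
\end{equation}

Let $\widetilde S$ be the universal cover of $S$, and define the space of paths
$$\Pa=\pi_1(S)\backslash\widetilde S^{\,N+1},$$
where the action is diagonal. Let $e:\Pa\to S\times S$ send $\mathbf x=(x_0,\dots,x_N)$ to the images of $x_0$ and $x_N$. The space of loops is
$$\Lo=\{(\mathbf x,\mathbf x')\in\Pa\times\Pa\mid e(\mathbf x)=e(\mathbf x')\}.$$
If we choose representatives with $x_0'=x_0$, then $x_N'=\gamma x_N$ for some $\gamma\in\pi_1(S)$. The conjugacy class of $\gamma$ is well defined and locally constant. So $\Lo$ is the disjoint union of open sets $\Lo_\alpha$, $\alpha\in\Cl$, and the open set $\Lo_1$ on which $\gamma=1$.

These spaces do not depend on a metric. A hyperbolic metric $h$ gives product area measures on $\Pa$, on the fibers of $e$, and on $\Lo$. (The fiber over $(x,y)$ is a union of copies of $\widetilde S^{N-1}$, one for each lift of $y$. To integrate over $\Lo$, integrate $\mathbf x$ and $\mathbf x'$ over a fiber, and then integrate over $S\times S$.) Define
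$$a(\mathbf x)=\prod_{i=1}^N\psi(d(x_{i-1},x_i)),\qquad P(x,y)=\int_{e^{-1}(x,y)}a^2,$$
and
$$F(\mathbf x,\mathbf x')=\frac{a(\mathbf x)\,a(\mathbf x')}{\sqrt{1+AP(e(\mathbf x))}},\qquad m_\alpha=\int_{\Lo_\alpha}F^2.$$
The function $P$ is the $N$--step transition density of the walk on $S$, so $\int_SP(x,y)\,dy=1$. The denominator of $F$ keeps the loops from concentrating in a small part of the surface.

The construction is natural under diffeomorphisms. Hence $m_\alpha$ is a function on $\T$, and $m_{f\alpha}\circ f=m_\alpha$ for $f\in\Mod(S)$. The functions $a$ and $F$ are smooth in the path and the metric, and have compact support, locally uniformly in the metric. So each $m_\alpha$ is smooth, and only finitely many are nonzero near any point of $\T$. Put $m=\sum_{\alpha\in\Cl}m_\alpha$.

\begin{lemma} \label{lowerbound}
At every point of $\T$ we have $m\geq 1/4$.
\end{lemma}

\begin{proof}
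The mean of $P$ over $S\times S$ is $1/A$, and $s\mapsto s^2/(1+As)$ is convex for $s\geq0$. By Jensen's inequality,
$$\int_\Lo F^2=\int_{S\times S}\frac{P^2}{1+AP}\geq A^2\cdot\frac{A^{-2}}{2}=\frac12.$$
On $\Lo_1$ the two paths have the same endpoints in $\widetilde S$. Dropping the denominator and using (\ref{choiceN}),
$$\int_{\Lo_1}F^2\leq\int_{\pi_1(S)\backslash\widetilde S^2}p_N(x,y)^2=A\int_{\mathbb H^2}p_N(x,y)^2\,dy\leq\frac14.$$
The difference of the two integrals is $m$.
\end{proof}

Now fix a tangent vector $v$, with $\mu$ and $h_t$ as in Section \ref{wpsection}. A dot denotes the derivative at $t=0$. All of the measures above have derivative zero, since the area form does. Set
$$c=2\pi\int_0^1\psi'(r)^2\,r^2\sinh r\,dr.$$

\begin{lemma} \label{derivative}
$\displaystyle\int_\Lo\dot F^2\leq 9cN|v|^2$.
\end{lemma}

\begin{proof}
We first estimate the contribution of a single path.

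\begin{claim}
$\displaystyle\int_\Pa\dot a^2\leq cNA|v|^2$.
\end{claim}

\begin{proof}
Write $\Psi(x,y)=\psi(d(x,y))$ and $\Psi_i=\Psi(x_{i-1},x_i)$, so that
$$\dot a=\sum_{i=1}^N\dot\Psi_i\prod_{k\neq i}\Psi_k.$$
Equation (\ref{mass}) holds for every $h_t$, and differentiating it gives
$$\int_{\widetilde S}\Psi(x,y)\dot\Psi(x,y)\,dy=0.$$
For $i<j$, integrate the product of the $i$th and $j$th summands of $\dot a$ over $x_N,\dots,x_{j+1}$ using (\ref{mass}), and then over $x_j$. The result is zero. In the square of the $i$th summand, (\ref{mass}) integrates out all variables except $x_{i-1}$ and $x_i$. Therefore
$$\int_\Pa\dot a^2=N\int_{\pi_1(S)\backslash\widetilde S^2}\dot\Psi^2.$$
With $r=d(x,y)$, inequality (\ref{variation}) and Cauchy--Schwarz give
$$\dot\Psi(x,y)^2\leq\psi'(r)^2\,r\int_{[x,y]}|\mu|^2\,ds.$$
In polar coordinates about $x$, the measure on $\pi_1(S)\backslash\widetilde S^2$ is $\sinh r\,dr$ times the Liouville measure on the unit tangent bundle of $X$, which has total mass $2\pi A$. The Liouville measure is invariant under the geodesic flow. So for fixed $r$ the integral of $\int_{[x,y]}|\mu|^2ds$ against it is $2\pi r\int_X|\mu|^2=2\pi rA|v|^2$, by (\ref{norm}). Integrating in $r$ proves the claim.
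\end{proof}

Let $J(x,y)=\int_{e^{-1}(x,y)}\dot a^2$. Since $\dot P=2\int_{e^{-1}(x,y)}a\dot a$, we have $\dot P^2\leq 4PJ$. Writing $a'$ for $a(\mathbf x')$,
$$\dot F=\frac{\dot a\,a'}{(1+AP)^{1/2}}+\frac{a\,\dot a'}{(1+AP)^{1/2}}-\frac{a\,a'A\dot P}{2(1+AP)^{3/2}}.$$
The square of either of the first two terms has integral
$$\int_{S\times S}\frac{JP}{1+AP}\leq\frac1A\int_{S\times S}J,$$
and the square of the third has integral
$$\int_{S\times S}\frac{P^2A^2\dot P^2}{4(1+AP)^3}\leq\int_{S\times S}\frac{A^2P^3J}{(1+AP)^3}\leq\frac1A\int_{S\times S}J.$$
By the claim, $\frac1A\int J\leq cN|v|^2$. The lemma follows from the triangle inequality in $L^2(\Lo)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{partition}]
Put $\varphi_\alpha=m_\alpha/m$. Only (\ref{fisher}) remains to be checked. We have $\dot m_\alpha=2\int_{\Lo_\alpha}F\dot F$, and hence $\dot m_\alpha^2\leq 4m_\alpha\int_{\Lo_\alpha}\dot F^2$. By Lemmas \ref{lowerbound} and \ref{derivative},
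$$\sum_\alpha\frac{\dot\varphi_\alpha^2}{\varphi_\alpha}=\frac1m\sum_\alpha\frac{\dot m_\alpha^2}{m_\alpha}-\frac{\dot m^2}{m^2}\leq 16\int_\Lo\dot F^2\leq 144\,cN|v|^2.$$
So we may take $L=144\,cN$.
\end{proof}

\section{The proofs}

Each argument below gives its statement for some universal constant. We take $C$ to be the largest of these, and also require $C\log 2\geq 1$.

\begin{proof}[Proof of Theorem \ref{form}]
With $\theta_\alpha$ from Lemma \ref{primitives} and $\varphi_\alpha$ from Proposition \ref{partition}, set
$$\theta=\sum_{\alpha\in\Cl}\varphi_\alpha\theta_\alpha.$$
This is smooth and $G$--invariant, and
$$\omega-d\theta=-\sum_\alpha d\varphi_\alpha\wedge\theta_\alpha.$$
Fix a point of $\T$ and an orthonormal basis $(e_i)$ of the tangent space, and let
$$T_{ij}=\sum_\alpha d\varphi_\alpha(e_i)\,\theta_\alpha(e_j).$$
For each $j$ and each unit vector $v$, Cauchy--Schwarz and (\ref{fisher}) give
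$$\Big(\sum_\alpha d\varphi_\alpha(v)\,\theta_\alpha(e_j)\Big)^2\leq L\sum_\alpha\varphi_\alpha\,\theta_\alpha(e_j)^2.$$
The maximum of the left side over $v$ is $\sum_iT_{ij}^2$. Summing over $j$, we obtain
$$\sum_{i,j}T_{ij}^2\leq L\sum_\alpha\varphi_\alpha|\theta_\alpha|^2\leq LK^2.$$
Therefore
$$|\omega-d\theta|^2=\sum_{i<j}(T_{ij}-T_{ji})^2\leq 2LK^2\leq C\log g.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(M,\rho,u)$ be the family, $n\geq 1$ its number of moduli, $k$ the complex dimension of $M$, and $\Omega$ a K\"ahler form on $M$. Apply Theorem \ref{form} to the monodromy group and put $\eta=\omega-d\theta$. The pullbacks of $\omega$, $\eta$ and $\theta$ descend to $M$, so by Stokes' Theorem
\begin{equation} \label{stokes}
\int_Mu^*\omega^n\wedge\Omega^{k-n}=\int_Mu^*\eta^n\wedge\Omega^{k-n}.
\end{equation}

Both integrands vanish where $du$ has rank less than $n$. On the nonempty open set where the rank is $n$, the first integrand is positive. At a point of this set let $V$ be the image of $du$, a complex subspace of dimension $n$. In a suitable real orthonormal coframe of $V$,
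$$\eta|_V=\sum_{j=1}^nb_j\,e^{2j-1}\wedge e^{2j},\qquad\sum_jb_j^2\leq|\eta|^2\leq C\log g.$$
Since $\omega^n|_V$ is $n!$ times the volume form of $V$, we have $\eta^n|_V=\pm b_1\cdots b_n\,\omega^n|_V$. The inequality of arithmetic and geometric means gives
$$|b_1\cdots b_n|\leq\Big(\frac{C\log g}{n}\Big)^{n/2}.$$
If $n>C\log g$, the right side of (\ref{stokes}) would thus be strictly smaller than the left.
\end{proof}

For Corollary \ref{groups} we need the compact case of \cite[Corollary 1.3]{DM}.

\begin{theorem}[{\bf Daskalopoulos--Mese}] \label{dm}
Let $M$ be a closed K\"ahler manifold, and suppose the image of $\rho:\pi_1(M)\to\Mod(S)$ contains two independent pseudo-Anosov elements. Then there is a $\rho$--equivariant pluriharmonic map $u:\widetilde M\to\T$. If $du$ has real rank at least $3$ at some point, then $u$ is holomorphic or antiholomorphic.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{groups}]
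Note that $n\geq 2$, since $C\log g\geq 1$.

(1) A cocompact lattice has a torsion free subgroup of finite index, so we may assume $\Gamma=\pi_1(M)$ with $M$ a closed aspherical K\"ahler manifold. Suppose the image $G$ of $\Gamma$ has small curve stabilizers. As $G$ is not virtually abelian, it preserves no multicurve, by (c). By (b) it contains two independent pseudo-Anosov elements. Let $u$ be the map from Theorem \ref{dm}.

The group $G$ is torsion free, so $\T/G$ is an aspherical manifold and $u$ descends to a homotopy equivalence $M\to\T/G$. Some closed $2n$--form on $\T/G$ therefore has nonzero pullback, and $du$ has real rank $2n\geq 4$ somewhere. Hence $u$ is holomorphic, after conjugating the complex structure of $M$ if necessary. This is a complete family with $n$ moduli, contradicting Theorem \ref{main}.

(2) Let $M$ be the manifold, $\Gamma$ its fundamental group and $\Pi\cong\pi_1(S)$ the normal subgroup. Suppose $\Gamma$ contains no $\mathbb Z^2$. Since $\Gamma$ is torsion free and $\Pi$ has trivial center, the centralizer of $\Pi$ in $\Gamma$ is then trivial. So the outer action $\rho:\Gamma\to\Out(\Pi)$ has kernel $\Pi$. Passing to a finite cover of $M$, we may assume its image $G$ is a torsion free subgroup of $\Mod(S)$. If a nontrivial element of $G$ fixed the conjugacy class of a nontrivial $\gamma\in\Pi$, one of its lifts would generate a copy of $\mathbb Z^2$ together with $\gamma$. So $G$ acts freely on $\Cl$. In particular $G$ has small curve stabilizers.

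Since $H^{2n+2}(\Gamma;\mathbb R)\neq 0$, the Lyndon--Hochschild--Serre spectral sequence gives a nonzero class $x\in H^p(G;W)$, where $p\geq 2n$ and $W=H^{2n+2-p}(\Pi;\mathbb R)$. Thus $G$ is infinite and not virtually cyclic. It preserves no multicurve, since it acts freely on $\Cl$, so it contains two independent pseudo-Anosov elements. Let $u$ be the map from Theorem \ref{dm}.

The group $\Gamma$ is the fundamental group of the universal curve over $\T/G$. Multiplying $\rho^*x$ by the vertical Euler class and integrating over the fiber gives $\chi(S)x$, so $\rho^*x\neq 0$. Representing $x$ by a closed $p$--form on $\T/G$ with values in the flat bundle defined by $W$, we see that $du$ has real rank at least $p\geq 2n$ somewhere. As in (1), this gives a complete family with at least $n$ moduli, contradicting Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
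Put $f_\alpha=\sqrt{\varphi_\alpha}\circ u$. By (\ref{fisher}) these functions on $\widetilde M$ are locally Lipschitz, and almost everywhere
$$\sum_\alpha f_\alpha^2=1,\qquad\sum_\alpha|df_\alpha|^2\leq\frac L4|du|^2.$$
Let $D$ be a relatively compact fundamental domain for $\pi_1(M)$. Only finitely many $f_\alpha$ are nonzero on $D$, and $\pi_1(M)$ acts freely on $\Cl$ by (a). By equivariance, each $f_\alpha$ is nonzero on only finitely many translates of $D$, so it has compact support. Hence
$$\lambda_0(\widetilde M)\int_{\widetilde M}f_\alpha^2\leq\int_{\widetilde M}|df_\alpha|^2.$$
Sum this over one $\alpha$ from each orbit. Again because the action is free, the result is
$$\lambda_0(\widetilde M)\int_D\sum_{\alpha\in\Cl}f_\alpha^2\leq\int_D\sum_{\alpha\in\Cl}|df_\alpha|^2,$$
and so $\lambda_0(\widetilde M)\vol(M)\leq\frac L4\int_M|du|^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signature}]
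Give the base $B$ its hyperbolic metric, and let $u:\mathbb H^2\to\T$ be the holomorphic classifying map. If a nontrivial element of $\pi_1(B)$ had monodromy which is not pseudo-Anosov, then a power of it would fix an element of $\Cl$, giving a copy of $\mathbb Z^2$ in $\pi_1(E)$. So Theorem \ref{energy} applies. Here $\lambda_0=1/4$, and $\int_B|du|^2=2\int_Bu^*\omega$ because $u$ is holomorphic. The last inequality of the preceding proof becomes
$$2\pi|\chi(B)|\leq 2L\int_Bu^*\omega.$$
The Weil--Petersson form $A\omega$ represents a universal positive multiple of the class $\kappa_1$ \cite{W1}, and $\kappa_1[B]=3\sigma(E)$ \cite{At}. Multiplying by $A=2\pi|\chi(S)|$, we find that $\chi(E)=\chi(S)\chi(B)$ is at most a universal constant times $L\,\sigma(E)$. This completes the proof.
\end{proof}

\end{document}
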